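\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{atheorem}[subsection]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
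\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}

\begin{document}
\title[Non-vanishing theorems for ball quotients]{Non-vanishing theorems for ball quotients at infinite level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a compact quotient of the complex $d$-ball, $d\geq 2$, attached to a central simple algebra which is ramified only above a prime $p$, with arbitrary local invariants. We show that its rational $p$-adic completed cohomology, at small enough tame level, is infinite dimensional in every degree $0<i<d$. When $d+1$ is prime, the rational cohomology of every congruence cover in these degrees is that of projective space. As an application, we show that the congruence kernels of these lattices surject onto $\Z_p^r$ for all $r$, which proves Serre's congruence subgroup conjecture for them.
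\end{abstract}

\maketitle

\section{Introduction}

This paper constructs classes in the completed cohomology of Shimura varieties, in degrees where there are no automorphic forms on the group to account for them. It applies them to the congruence subgroup problem for complex hyperbolic lattices. The classes come from $p$-adic theta series on unitary groups of division algebras, groups which have no classical theta lifts from $\UU(1)$.

\medskip

The completed cohomology of a Shimura variety vanishes above the middle degree \cite{scholze,HJ,He}. For Hodge type groups split at $p$, Caraiani, Gulotta and Johansson proved vanishing with compact supports already at unipotent level \cite{CGJ}. Below the middle degree, such theorems give upper bounds on the size of completed homology, as conjectured in \cite{CE}, and Lan and Pan have restricted the infinitesimal characters that can occur \cite{LP}. We ask what is actually there. The known source of large groups in these degrees, for a compact Shimura variety, is the non-tempered part of the automorphic spectrum. We study varieties for which that source can be absent.

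Let $E$ be a CM field with maximal totally real subfield $F$. Let $B$ be a central simple $E$-algebra of degree $n\geq 3$, with an involution inducing complex conjugation on $E$. Let $G=\SU(B)$, a group over $F$, and assume that
\[
G(F\otimes\R)\cong \SU(d,1)\times \SU(n)^{[F:\Q]-1},\qquad d=n-1.
\]
Up to commensurability, every arithmetic lattice in $\SU(d,1)$ comes from such a group. It is of the \emph{first type} if $B$ is a matrix algebra. We assume throughout that $B$ is \emph{not} a matrix algebra. For a neat compact open subgroup $K\subseteq G(\A_f)$, the quotient $X_K$ of the $d$-ball by $G(F)\cap K$ is then a connected smooth projective variety. Set
\[
\tH^i(K^p)=\varprojlim_r\varinjlim_{K_p}H^i(X_{K^pK_p},\Z/p^r).
\]

\begin{atheorem}[Theorem \ref{main}]\label{main intro}
Assume that $B$ is split at every place of $E$ not dividing $p$. Then, for all sufficiently small $K^p$,
\[
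\dim_{\Q_p}\tH^i(K^p)[1/p]=\infty\qquad\text{for all }0<i<d.
\]
\end{atheorem}

There is no condition on $p$, on its ramification in $E$, or on the invariants of $B$ above $p$. In particular $X_K$ need not admit a $p$-adic uniformization. Examples with $B$ a division algebra exist for every $d$ and $p$: take $E$ imaginary quadratic with $p$ split, and invariants $\pm a/n$ with $a$ prime to $n$.

To see the contrast with finite level, suppose that $n$ is prime. Clozel \cite{clozel} proved that $H^i(X_K,\Q)\cong H^i(\mathbb{P}^d,\Q)$ for all $i<d$ and all $K$; for $n=3$ see also \cite{rogawski}. So the groups in Theorem \ref{main intro} are, apart from the powers of the canonical class, assembled from torsion in the cohomology of the $X_K$.

\medskip

The proof uses the reductions of two different Shimura varieties at two different primes. First we reduce $X_K$ modulo an auxiliary inert prime $\ell\neq p$. Its supersingular locus is a union of Deligne--Lusztig varieties, indexed by a double coset space of a definite inner form $I$ of $G$ \cite{RZ,VW}. We show that their first homology groups map compatibly into the Weil representation at $\ell$. After enlarging the ball quotient so that a weak Lefschetz theorem applies, this turns $p$-adic automorphic forms on a definite group which transform under the Weil representation at $\ell$ into classes in $\tH^1$.

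To find such forms, we reduce modulo $p$. As $B$ is ramified only above $p$, the group $I$ acts by quasi-isogenies on the reduction of a CM abelian variety of dimension $n[F:\Q]$. That abelian variety is a point on the Shimura variety of a hermitian space over $E$, whose signature is dictated by the invariants of $B$, and this Shimura variety does carry holomorphic theta series. Evaluating them along the isogeny class gives the forms we need. Higher degrees are reached by cup products.

Several ingredients are borrowed. Theta series were used to construct $H^1$ for lattices of the first type by Kazhdan \cite{kazhdan} and Shimura \cite{shimura}. Evaluating modular forms on a supersingular isogeny class is an idea of Serre \cite{serre-letters}. Its $p$-adic form is due to Howe \cite{howe}, who treats $\mathrm{GL}_2$ using a fibre of the Hodge--Tate period map. The cohomology of the Deligne--Lusztig varieties was computed by Muller \cite{muller}.

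\medskip

Our application concerns the congruence kernel $\mathscr{C}(G)$, the kernel of the map from the profinite completion of $G(F)\cap K$ to $K$. Serre's conjecture \cite{serre-csp} predicts that it is infinite, because $G$ has real rank one. For lattices of the first type this follows from the existence of congruence covers with positive first Betti number. That argument is not available for other $B$, and the problem is recorded as open in \cite{LRPC} already for $d=2$.

\begin{atheorem}[Theorem \ref{csp}]\label{csp intro}
Assume that $B$ is split at every place of $E$ not dividing $p$. Then $\mathscr{C}(G)$ surjects continuously onto $\Z_p^r$ for every $r$. In particular it is infinite, and the arithmetic subgroups of $G$ do not have the congruence subgroup property.
\end{atheorem}

The hypothesis holds for the lattices of all fake projective planes, by their classification \cite{PY,CS}. Our method says nothing about algebras ramified above two rational primes (see Remark \ref{one prime}), and we do not determine the exact codimensions of the completed homology groups.

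\medskip

Section \ref{sec: prelim} contains the local results at $\ell$. Section \ref{sec: shimura} introduces the two Shimura varieties and their reductions. Theorem \ref{main intro} is proved in Section \ref{sec: main}, and Theorem \ref{csp intro} in Section \ref{sec: csp}.

\subsection*{Notation} We write $\A$ for the adeles of $F$. Superscripts indicate omitted places, so $\A_f^p$ omits the infinite places and all places above $p$, and $F_p=F\otimes\Q_p$. We let $C$ be the completion of $\ol{\Q}_p$ and fix a field isomorphism $C\cong\CC$. We use weak and strong approximation for simply connected groups as in \cite[Chapter 7]{PR}.

\section{Preliminaries on Rapoport--Zink spaces}\label{sec: prelim}

In this section $\ell\geq5$ is a prime different from $p$, and $\cO=\Z_{\ell^2}$. Cohomology of a scheme over $\F_{\ell^2}$ means \'etale cohomology of its base change to $\ol{\F}_\ell$.

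\subsection{Bruhat--Tits strata}

Let $N\geq3$. Let $\cN$ be the reduced subscheme of the height zero part of the unramified unitary Rapoport--Zink space of signature $(1,N-1)$. It is a scheme over $\F_{\ell^2}$ with an action of $J=\SU(\VV)$, for a certain $N$-dimensional hermitian space $\VV$ over $\Q_{\ell^2}$.

We scale the form on $\VV$ so that the vertices of the building of $J$ are the lattices $\Lambda$ with $\ell\Lambda\subseteq\Lambda^\vee\subsetneq\Lambda$, and each $\ol\Lambda=\Lambda/\Lambda^\vee$ is a hermitian space over $\F_{\ell^2}$ of odd dimension. We call these lattices \emph{vertex lattices}, and $t(\Lambda)=\dim\ol\Lambda$ the \emph{type}. The group $J$ is transitive on maximal chains of vertex lattices. The image in $\UU(\ol\Lambda)$ of the stabilizer $J_\Lambda$ contains $\SU(\ol\Lambda)$.

\begin{thm}[Vollaard--Wedhorn, Muller]\label{VW}
The scheme $\cN$ is geometrically connected. To each vertex lattice $\Lambda$, of type $t=2s+1$, is attached a smooth projective geometrically irreducible subscheme $\cN_\Lambda\subseteq\cN$ of dimension $s$, with $g\cN_\Lambda=\cN_{g\Lambda}$ for $g\in J$, such that:
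\begin{enumerate}
\item The $\cN_\Lambda$ of maximal type are the irreducible components of $\cN$. The intersection $\cN_\Lambda\cap\cN_{\Lambda'}$ is $\cN_{\Lambda\cap\Lambda'}$ if $\Lambda\cap\Lambda'$ is a vertex lattice, and is empty otherwise.
\item $\cN_\Lambda$ is $J_\Lambda$-equivariantly isomorphic to the variety of $(s+1)$-dimensional subspaces $U$ of $\ol\Lambda$ with $U^\perp\subseteq U$. Here the form is extended linearly in the first variable and Frobenius-semilinearly in the second. For $\Lambda'\subseteq\Lambda$, the subvariety $\cN_{\Lambda'}$ is the locus $U\subseteq\Lambda'/\Lambda^\vee$.
\item If $t\geq3$, then $H^1(\cN_\Lambda,C)$ is an irreducible representation of $\SU(\ol\Lambda)$ of dimension $(\ell^t-\ell)/(\ell+1)$. The geometric Frobenius of $\F_{\ell^2}$ acts on it by $-\ell$.
\end{enumerate}
\end{thm}

\begin{proof}
Everything except (3) is in \cite{VW}; see Theorems A and B and Corollary C there. The main theorem of \cite{muller} gives the Frobenius eigenvalue and identifies $H^1$ with the unipotent representation of $\UU(\ol\Lambda)$ attached to the partition $(t-1,1)$. This has the stated dimension, and unipotent representations remain irreducible on $\SU(\ol\Lambda)$.
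\end{proof}

We write $H_1(\cN_\Lambda)$ for the $\Z_p$-dual of the finite free module $H^1(\cN_\Lambda,\Z_p)$, and $H_1(\cN_\Lambda,C)=H_1(\cN_\Lambda)\otimes C$.

\begin{lem}\label{cup}
Let $\Lambda$ have type $2s+1\geq3$.
\begin{enumerate}
\item If $0\neq y_1\in H^1(\cN_\Lambda,C)$ and $i\leq2s$, there are $y_2,\dots,y_i\in H^1(\cN_\Lambda,C)$ with $y_1\cup\dots\cup y_i\neq0$.
\item If $\Lambda'\subseteq\Lambda$ is a vertex lattice, then $H_1(\cN_{\Lambda'},C)\to H_1(\cN_\Lambda,C)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Passing to annihilators identifies $\cN_\Lambda$ with the variety of totally isotropic $s$-dimensional subspaces of the dual of $\ol\Lambda$; this is the point of view of \cite{cheng}. Choose a basis $e_0,e_1,\dots,e_s,f_1,\dots,f_s$ of the dual whose only nonzero pairings are $(e_0,e_0)=(e_a,f_a)=(f_a,e_a)=1$. The subspaces with a basis of the form $e_a+x_ae_0+\sum_b y_{ab}f_b$, $1\leq a\leq s$, form an open subset, with equations
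\[
y_{ab}+y_{ba}^\ell+x_ax_b^\ell=0\qquad(1\leq a,b\leq s).
\]
This subset is finite over the affine space with coordinates $x_a$. Let $Z$ be the smooth projective curve $y+y^\ell+x^{\ell+1}=0$, which has positive genus. The coordinates $(x_a,y_{aa})$ define a dominant rational map $\cN_\Lambda\dashrightarrow Z^s$. It is a morphism, since $\cN_\Lambda$ is smooth and $Z^s$ embeds in an abelian variety. Hence $H^*(Z^s,C)$ injects into $H^*(\cN_\Lambda,C)$, and some product of $2s$ classes of degree one is nonzero. The classes $y_1$ killed by all products of $2s-1$ classes of degree one thus form a proper subrepresentation of $H^1(\cN_\Lambda,C)$, which must be zero. This proves (1).

In (2) the source is zero if $t(\Lambda')=1$. Otherwise the kernel is stable under $\SU(\ol{\Lambda}{}')$, so it suffices to show that the map is nonzero, and for this we may assume $t(\Lambda')=3$. We can then choose the basis so that $\cN_{\Lambda'}$ consists of the subspaces containing $e_2,\dots,e_s$. This curve maps isomorphically to the first factor of $Z^s$.
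\end{proof}

\subsection{The Weil representation}\label{subsec: weil}

Give $\VV$ the symplectic form $\tr(\delta(\cdot,\cdot))$, where $\delta\in\cO^\times$ has trace zero, and fix a character of $\Q_\ell$ with kernel $\Z_\ell$. Let $\omega$ be the associated smooth Weil representation of the Heisenberg group of $\VV$ and of the metaplectic double cover of $\Sp(\VV)$. The $\CC^1$-extension obtained from this cover splits over $\UU(\VV)$. Since $J$ is perfect, the splitting is unique on $J$ and takes values in the double cover. So $J$ acts on $\omega$.

For a lattice with $\ell\Lambda\subseteq\Lambda^\vee\subseteq\Lambda$, let $\omega_\Lambda\subseteq\omega$ be the subspace fixed by the elements of $\Lambda^\vee$ in the Heisenberg group. It is the irreducible representation of the finite Heisenberg group of $\ol\Lambda$. The next lemma is a form of the lattice model \cite[Chapitre 2]{MVW}. It holds for any hermitian space of dimension at least $3$, and we allow $\Lambda=\Lambda^\vee$.

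\begin{lem}\label{lattice model}
The group $J_\Lambda$ acts on $\omega_\Lambda$ through its image in $\UU(\ol\Lambda)$, and $\SU(\ol\Lambda)$ acts by the Weil representation of the finite group $\Sp(\ol\Lambda)$.
\end{lem}

\begin{proof}
Let $P$ be the stabilizer of $\Lambda$ in $\Sp(\VV)$. By Schur's lemma, its double cover acts on $\omega_\Lambda$ by the finite Weil representation twisted by a character. The square of this character descends to $P$. The group $P$ is generated by affine root subgroups and $\ell\geq5$, so $P$ is perfect. Hence the character takes values in $\{\pm1\}$. Neither $\SU(\ol\Lambda)$ nor the kernel of $J_\Lambda\to\UU(\ol\Lambda)$ has a character of order two, the latter being an extension of $\SU(\Lambda^\vee/\ell\Lambda)$ by a pro-$\ell$ group.
\end{proof}

\begin{prop}\label{j}
Assume $N\geq5$. There are injective linear maps
\[
j_\Lambda\colon H_1(\cN_\Lambda,C)\to\omega,
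\]
one for each vertex lattice, which are compatible with inclusions of lattices and satisfy $j_{g\Lambda}(gx)=\omega(g)j_\Lambda(x)$ for $g\in J$.
\end{prop}

\begin{proof}
Fix a maximal chain $\Lambda_1\subset\Lambda_3\subset\dots\subset\Lambda_t$, indexed by type, so $t\geq5$. The Weil representation of $\SU_t(\F_\ell)$ is the sum of one irreducible representation of dimension $(\ell^t-\ell)/(\ell+1)$ and $\ell$ irreducible representations of dimension $(\ell^t+1)/(\ell+1)$. The first is the only irreducible representation of its dimension \cite[\S4]{TZ}. By Theorem \ref{VW}(3) and Lemma \ref{lattice model}, there is therefore an $\SU(\ol\Lambda_t)$-equivariant embedding
\[
j\colon H_1(\cN_{\Lambda_t},C)\to\omega_{\Lambda_t},
\]
unique up to a scalar. For $\Lambda$ in the chain, let $j_\Lambda$ be the composite of $j$ with the injection of Lemma \ref{cup}(2).

We claim that $j_\Lambda$ takes values in $\omega_\Lambda$. Let $0\neq e\in\Lambda^\vee/\Lambda_t^\vee$. The transvections $u_c\colon x\mapsto x+c\delta(x,e)e$, $c\in\F_\ell$, lie in $\SU(\ol\Lambda_t)$. They are the identity on $\Lambda/\Lambda_t^\vee$, hence on $\cN_\Lambda$, so they fix the image of $j_\Lambda$. Decompose $\omega_{\Lambda_t}$ under the subgroup $\F_{\ell^2}e$ of the Heisenberg group, with eigenspaces indexed by $a\in\F_{\ell^2}$. By the formulas of the Schr\"odinger model, $u_c$ acts on the $a$-eigenspace by $\psi_0(ca\bar a)$, for a nontrivial character $\psi_0$ of $\F_\ell$. So a vector fixed by all $u_c$ is fixed by $e$. This proves the claim.

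Next we show that $j$ is $J_{\Lambda_t}$-equivariant. By uniqueness, $j\circ g=\kappa(g)\,\omega(g)\circ j$ for a character $\kappa$ of $J_{\Lambda_t}$ which factors through $g\mapsto\det(g\mid\ol\Lambda_t)$. If $N$ is odd, then $t=N$ and this determinant is $1$. If $N$ is even, then $t=N-1$ and there are orthogonal decompositions
\[
\Lambda_t=(\cO e+\cO f)\oplus\Lambda''\oplus\cO v,\qquad
\Lambda_{t-2}=(\cO e+\ell\cO f)\oplus\Lambda''\oplus\cO v,
\]
with $e,f$ isotropic, $(e,f)=\ell^{-1}$ and $(v,v)=1$. For $a\in\cO^\times$, let $g\in J$ multiply $e,f,v$ by $a,\bar a^{-1},\bar a/a$ and fix $\Lambda''$. It acts trivially on $\ol\Lambda_{t-2}$, hence on both $H_1(\cN_{\Lambda_{t-2}},C)$ and $\omega_{\Lambda_{t-2}}$. As $t-2\geq3$, the map $j_{\Lambda_{t-2}}$ is nonzero, so $\kappa(g)=1$. The determinants $a/\bar a$ exhaust the elements of norm one, so $\kappa=1$.

It follows that $j_\Lambda$ is equivariant for $J_\Lambda\cap J_{\Lambda_t}$. If $\Lambda\neq\Lambda_t$, this group surjects onto $\UU(\ol\Lambda)$, since the determinant of a lift can be corrected on a hyperbolic plane. By Lemma \ref{lattice model} and the claim, $j_\Lambda$ is then $J_\Lambda$-equivariant. So $j_{g\Lambda}=\omega(g)j_\Lambda g^{-1}$ is well defined. These maps are compatible with inclusions, because any pair $\Lambda'\subseteq\Lambda$ is a $J$-translate of a pair in our chain.
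\end{proof}

\subsection{Gluing}

Call a discrete cocompact subgroup $\Delta\subseteq J$ \emph{small} if $\gamma\cN_\Lambda\cap\cN_\Lambda=\emptyset$ for all $\Lambda$ and all $1\neq\gamma\in\Delta$. For a $\Z/p^r$-module $R$, let $\mathscr{H}(R)$ be the module of families $\beta_\Lambda\in\Hom(H_1(\cN_\Lambda),R)$, indexed by the vertex lattices and compatible with inclusions.

\begin{prop}\label{glue}
For small $\Delta$ there is a linear map
\[
c\colon\mathscr{H}(R)^\Delta\to H^1(\Delta\backslash\cN,R),
\]
functorial in $\Delta$ and $R$, such that $c(\beta)$ pulls back to $(\ell+1)^2\beta_\Lambda$ on every $\cN_\Lambda$.
\end{prop}

\begin{proof}
The irreducible components of $Y=\Delta\backslash\cN$ are isomorphic to strata $\cN_\Lambda$, and their multiple intersections are disjoint unions of strata. The spectral sequence of this closed cover gives an exact sequence
\[
0\to E_2^{1,0}\to H^1(Y,R)\to E_2^{0,1}\xrightarrow{d_2}E_2^{2,0},
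\]
equivariant for the Frobenius $\tau$ of $\F_{\ell^2}$. The strata are geometrically connected, so $\tau$ acts trivially on $E_2^{1,0}$ and $E_2^{2,0}$. The family $\beta$ defines an element of $E_2^{0,1}$ on which $\tau$ acts by $-\ell$. Hence $(\ell+1)d_2\beta=0$, and $(\ell+1)\beta$ has a lift $\tilde\beta\in H^1(Y,R)$. Set $c(\beta)=(1-\tau)\tilde\beta$. This does not depend on the lift, which gives linearity and functoriality.
\end{proof}

\section{Shimura varieties}\label{sec: shimura}

From now on $B$ and $G$ are as in the introduction, and $B$ is split away from $p$.

\subsection{Setup}

We realize $G$ by a PEL datum, and embed it in a larger one so that Proposition \ref{j} applies for every $n\geq3$.

Choose a positive involution $*$ on $D=B^{\mathrm{op}}$. There is a free $D$-module $W$ of rank one with a $*$-hermitian alternating $\Q$-valued form such that $\End_D(W)=B$ as algebras with involution. For a suitable CM type $\Phi$ of $E$, its signature is $(1,n-1)$ at one $\tau_0\in\Phi$ and $(0,n)$ at the rest of $\Phi$. Let $W_0$ be a second such module, of signature $(0,n)$ at all of $\Phi$. Set $W^+=W\oplus W_0$ and let $G^+\supseteq G$ be its special unitary group, which has signature $(1,2n-1)$ at $\tau_0$. Both groups are anisotropic, since a nonzero totally isotropic submodule would force both entries of the signature to be at least the index of $B$.

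Fix a $*$-stable order in $D$ and lattices $L\subseteq W$, $L_0\subseteq W_0$ which it preserves and on which the forms are integral. For $M\geq3$, let $K(M)\subseteq G(\A_f)$ and $K^+(M)\subseteq G^+(\A_f)$ be the principal congruence subgroups of level $M$ for $L$ and $L\oplus L_0$. They define ball quotients $X(M)\to X^+(M)$ of dimensions $n-1$ and $2n-1$. These are connected components of the corresponding complex PEL moduli varieties.

Choose a prime $\ell\geq5$, $\ell\neq p$, at which the integral PEL data are unramified, and whose Frobenius in the Galois closure of $E$ is complex conjugation. Then $\ell$ splits completely in $F$, and every place of $F$ above $\ell$ is inert in $E$. Fix an embedding $\ol\Q\to\ol\Q_\ell$, and let $v_0\mid\ell$ be the place of $F$ induced by $\tau_0$. All levels $M$ will be prime to $\ell$.

The moduli problems of \cite[\S5]{kottwitz} give smooth models of $X(M)$ and $X^+(M)$ over the Witt vectors of $\ol\F_\ell$. They are projective because the groups are anisotropic \cite{lan}. The map $X(M)\to X^+(M)$ extends to the models as $A\mapsto A\times A_0$, where $A_0$ is the abelian scheme attached to $L_0$. We write $\ol X(M)$ and $\ol X{}^+(M)$ for the special fibres. By smooth and proper base change, they have the same cohomology rings with $p$-power torsion coefficients as $X(M)$ and $X^+(M)$, compatibly with all these maps.

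\subsection{The supersingular locus}\label{subsec: ss}

Let $Y(M)\subseteq\ol X(M)$ and $Y^+(M)\subseteq\ol X{}^+(M)$ be the supersingular loci.

\begin{prop}\label{lefschetz}
Both loci are nonempty and connected. For every $\Z/p^r$-module $R$, the restriction map $H^1(\ol X{}^+(M),R)\to H^1(Y^+(M),R)$ is an isomorphism.
\end{prop}

\begin{proof}
Let $(\ol X,Y)$ be either pair, and let $N=n$ or $2n$ accordingly. By Morita equivalence, the $\ell$-divisible group of a point of $\ol X$ amounts to a unitary $\ell$-divisible group of signature $(1,N-1)$ at $v_0$, and groups of signature $(0,N)$ at the other places above $\ell$. The Ekedahl--Oort strata are thus classified as in \cite{BW}. There is one of each dimension $0,\dots,N-1$, and $Y$ is the union of those of dimension at most $s=\lfloor(N-1)/2\rfloor$.

The strata are smooth and equidimensional \cite{ViW}. They are affine because $\ol X$ is projective \cite[\S I.2]{GK}. By Artin vanishing and Poincar\'e duality, a stratum of dimension $e$ has no compactly supported cohomology in degrees less than $e$. Hence $H^i_c(\ol X\setminus Y,R)=0$ for $i\leq s$, and $H^i(\ol X,R)\to H^i(Y,R)$ is an isomorphism for $i<s$. Finally, $s\geq1$ for $N=n$ and $s\geq2$ for $N=2n$.
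\end{proof}

Choose a compatible system of points of the $Y(M)$. It gives a supersingular abelian variety $\mathbf{A}$ with $D$-action, polarization and full level structure away from $\ell$. Let $\mathbf{A}^+$ be its product with the reduction of $A_0$, and set
\[
\fB=\End^0_D(\mathbf{A}^+).
\]
This is a central simple $E$-algebra of degree $2n$ with a positive involution, and it contains the symmetric idempotent $\varepsilon$ cutting out $\mathbf{A}$. Set
\[
I=\SU(\varepsilon\fB\varepsilon)\ \subseteq\ I^+=\SU(\fB).
\]
These groups are compact at infinity. At finite places not dividing $\ell$, the level structure identifies $\fB$ with $\End_D(W^+)$. At a place $v\mid\ell$, we have $\fB\otimes_FF_v=\End(\VV_v^+)$ for a hermitian space $\VV^+_v$ over $\Q_{\ell^2}$. In particular \emph{$\fB$ is split away from $p$}.

Write $\cN,\VV,J$ and $\cN^+,\VV^+,J^+$ for the objects of Section \ref{sec: prelim} with $N=n$ and $N=2n$. Then $\VV^+_{v_0}=\VV^+=\VV\oplus\VV_0$, $I(F_{v_0})=J$ and $I^+(F_{v_0})=J^+$. The uniformization theorem \cite[Theorem 6.30]{RZ} describes the connected components of the supersingular loci through $\mathbf{A}$ and $\mathbf{A}^+$. Together with Proposition \ref{lefschetz}, it gives
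\begin{equation}\label{unif}
Y(M)=\Delta(M)\backslash\cN=I(F)\backslash\bigl(\cN\times I(\A_f^{v_0})/K_I(M)\bigr),
\end{equation}
and likewise $Y^+(M)=\Delta^+(M)\backslash\cN^+$. Here $K_I(M)$ agrees with $K(M)$ away from $\ell$, and is the stabilizer of a self-dual lattice at each $v\mid\ell$, $v\neq v_0$. The group $\Delta(M)$ is $I(F)\cap K_I(M)$, and $K_I^+(M)$ and $\Delta^+(M)$ are defined in the same way.

We have used that a unitary similitude stabilizing such a component lies in the special unitary group: its multiplier is a positive unit of $\Z$, and its reduced norm is a root of unity congruent to $1$ modulo $M$. The second equality in \eqref{unif} is strong approximation.

The map $Y(M)\to Y^+(M)$ is induced by the $J$-equivariant embedding $\cN\to\cN^+$ given by the product with the $\ell$-divisible group of $A_0$. The Dieudonn\'e module of that group defines a self-dual lattice $\Lambda_0\subseteq\VV_0$, and the embedding identifies $\cN_\Lambda$ with $\cN^+_{\Lambda\oplus\Lambda_0}$.

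Finally, $\Delta^+(M)$ is small for all sufficiently divisible $M$ prime to $p\ell$. Indeed, by cocompactness only finitely many conjugacy classes in a given $\Delta^+(M_0)$ violate the condition, and its normal subgroups $\Delta^+(M)$ have trivial intersection.

\subsection{Automorphic forms on an isogeny class}\label{subsec: ev}

We now realize the same algebra $\fB$ in characteristic $p$.

\begin{lem}\label{CM}
There is a polarized abelian scheme $\cA$ of dimension $2n[F:\Q]$, over the ring of integers of a finite extension of $\Q_p$, with the following properties. The field $E$ acts on $\cA$ up to isogeny, and the Rosati involution induces complex conjugation on $E$. There is an isomorphism of $E$-algebras with involution
\[
\fB\cong\End^0_E(\cA_{\ol\F_p}),
\]
under which $\varepsilon$ comes from $\End^0_E(\cA)$.
\end{lem}

\begin{proof}
For each place $w\mid p$ of $E$ choose a rational number $a_w\in[0,1]$ with
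\[
a_w+a_{\bar w}=1,\qquad a_w[E_w:\Q_p]\equiv\inv_w\fB\pmod\Z.
\]
This is possible because the involution forces $\inv_{\bar w}\fB=-\inv_w\fB$, and $\inv_w\fB=0$ if $w=\bar w$. In the latter case $a_w=1/2$ and $[E_w:\Q_p]$ is even.

Let $E'\subseteq\fB$ be the subalgebra generated by $E$ and a regular symmetric element commuting with $\varepsilon$. It has degree $2n$ over $E$ and contains $\varepsilon$. It is a product of CM fields, each of which splits $\fB$. So for each place $w'\mid w$ of $E'$, the number $a_w[E'_{w'}:\Q_p]$ is an integer. We may therefore choose a CM type of $E'$ containing exactly this many of the embeddings $E'\to C$ that induce $w'$. Let $\cA$ be an abelian variety of this CM type, with its good reduction model.

By the Shimura--Taniyama formula \cite{tate}, the Frobenius $\pi\in E'$ of the reduction, over a field with $q$ elements, satisfies $w'(\pi)/w'(q)=a_w$. Then $\pi^{2n}/N_{E'/E}(\pi)$ has absolute value one at every place, so it is a root of unity. After enlarging the finite field, we may assume that $\pi\in E$ and that all endomorphisms of the reduction are defined. By Tate's theorem \cite{tate}, $\End^0_E(\cA_{\ol\F_p})$ is then central simple over $E$, split away from $p$, with invariant $a_w[E_w:\Q_p]$ at $w$. It contains $E'$ as a maximal commutative subalgebra. So it is isomorphic to $\fB$, and by Skolem--Noether we may take the isomorphism to be the identity on $E'$.

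Choose a polarization $\lambda$ of $\cA$ whose Rosati involution $x\mapsto x'$ is complex conjugation on $E'$. The given involution of $\fB$ agrees with it on $E'$, so it has the form $x\mapsto b^{-1}x'b$ with $b\in E'^\times$ and $\bar b=b$. Both involutions are positive, so the sign of $b$ is constant above each real place of $F$. After multiplying by an element of $F^\times$, we may assume that $b$ is totally positive and integral. Now replace $\lambda$ by $\lambda\circ b$.
\end{proof}

\begin{rem}\label{one prime}
This is the only place where we use that $B$ is split away from $p$. The hypothesis is necessary for the lemma, since $\fB$ acts on the Tate modules of $\cA$, which have rank $2n$ over $E$.
\end{rem}

Let $V^+=H_1(\cA(\CC),\Q)$ and $V=\varepsilon V^+$. The Riemann form makes them skew-hermitian spaces over $E$, of dimensions $2n$ and $n$. Set $H=\UU(V^+)$ and $U=\UU(\fB)$. The action on Tate modules gives identifications
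\[
U(\A_f^p)=H(\A_f^p),\qquad I(\A_f^p)=\SU(V)(\A_f^p).
\]

For neat $K\subseteq H(\A_f)$, let $P_K$ be the complex variety classifying tuples $(A,\eta K,\alpha)$ up to quasi-isogenies preserving all structures, where:
\begin{itemize}
\item $A$ is a polarized abelian variety with $E$-action;
\item $\eta$ is an isometry from $V^+\otimes_F\A_f$ to the rational adelic Tate module of $A$;
\item $\alpha\colon\Lie\cA_C\to\Lie A$ is an $E\otimes C$-linear isomorphism.
\end{itemize}
By the Hasse principle for hermitian spaces, these conditions force $H_1(A,\Q)\cong V^+$. So $P_K$ is the frame bundle of the Hodge bundle over the locally symmetric variety of $H$ of level $K$. There is a natural map $H(F)\backslash H(\A)\to P_K(\CC)$, which sends $h\in H(\A_f)$ to $(\cA_C,hK,\mathrm{id})$.

Let $\mathscr{M}$ be the space of holomorphic automorphic forms on $H(F)\backslash H(\A)$ of some fixed scalar weight. Each $f\in\mathscr{M}$ is the pullback of a regular function on some $P_K$, which we also call $f$. Algebraicity follows from GAGA and the Koecher principle, as the symmetric domain of $H$ has no factor of dimension one.

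The next proposition adapts the construction of \cite{serre-letters,howe}.

\begin{prop}\label{ev}
There is an $H(\A_f^p)$-equivariant linear map
\[
\ev\colon\mathscr{M}\to\{\text{continuous functions }U(F)\backslash U(\A_f)\to C\}
\]
such that $\ev(f)(h)=f(h)$ for all $h\in H(\A_f^p)$. Here $C$ has its $p$-adic topology.
\end{prop}

\begin{proof}
View $\cA$ over the ring of integers $O\subseteq\cO_C$ of a finite extension of the completed maximal unramified extension of $\Q_p$. Set $\cG=\cA[p^\infty]$ and $R=O/p$. By rigidity of quasi-isogenies, $U(F)$ acts on $\cA_R$ and $U(F_p)$ acts on $\cG_R$ by quasi-isogenies.

For $g\in U(F_p)$ there are an abelian scheme $A_g$ over $R$, a $p$-power quasi-isogeny $\rho_g\colon\cA_R\to A_g$, and an identification $A_g[p^\infty]=\cG_R$ under which $\rho_g$ induces $g^{-1}$. Transport the polarization and the action of an order of $E$ along $\rho_g$. Since $g$ is $E$-linear and unitary, they induce the original structures on $\cG_R$; in particular they are genuine homomorphisms. By the Serre--Tate theorem and Grothendieck's algebraization theorem, $A_g$ lifts with these structures to an abelian scheme $\cA_g$ over $O$ whose $p$-divisible group is $\cG$.

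Thus $\cA_g$ has the same $p$-adic Tate module and the same Lie algebra as $\cA$. This defines $\eta_p$ and $\alpha$. For $h\in U(\A_f^p)$, set $\eta^p=\rho_g\circ h$. We obtain a compatible system of points $x(g,h)\in P_K(C)$, and we define
\[
\ev(f)(g,h)=f(x(g,h)).
\]
Equivariance and the formula $\ev(f)(h)=f(h)$ are clear. If $\gamma\in U(F)$, the quasi-isogeny $\rho_{\gamma g}\circ\gamma\circ\rho_g^{-1}\colon A_g\to A_{\gamma g}$ is the identity on $\cG_R$. So it lifts to $O$, and it shows that $x(\gamma g,\gamma h)=x(g,h)$.

It remains to prove continuity. By equivariance it suffices to treat $g\mapsto f(x(g,1))$. We may assume that $f$ has principal level $M'p^m$ with respect to $H_1(\cA(\CC),\Z)$, where $M'\geq3$ is prime to $p$. Let $\mathcal{P}$ be the separated $O$-scheme, locally of finite type, which classifies polarized abelian schemes of the same dimension and degree as $\cA$, equipped with an action of the order, a level $M'$ structure, a tuple of $2\dim\cA$ points killed by $p^m$, and a basis of the Lie algebra. Then $P_K$ is a locally closed subvariety of $\mathcal{P}_C$, and $x(g,1)\in\mathcal{P}(\cO_C)$.

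Let $r\geq1$. Any $u\in U(F_p)$ close enough to $1$ lies in $1+p^{r'}\End(\cG_R)$ with $r'$ as large as we like. By \cite[Lemma 1.1.3]{katz}, it then lifts to an automorphism of $\cG_{O/p^r}$ which is trivial on the $p^m$-torsion and on the Lie algebra. By the Serre--Tate theorem, $x(gu,1)$ and $x(g,1)$ have the same image in $\mathcal{P}(\cO_C/p^r)$. So $g\mapsto x(g,1)$ is continuous for the $p$-adic topology of $P_K(C)$, and regular functions are continuous for this topology.
\end{proof}

\section{The non-vanishing theorem}\label{sec: main}

\subsection{First reductions}

For $M\geq3$ prime to $p\ell$, let $\tH^i(M)$ be the completed cohomology of the tower $(X(Mp^m))_m$.

\begin{thm}\label{main}
There is an $M$ such that $\tH^i(M)[1/p]$ is infinite dimensional for all $1\leq i\leq2\lfloor d/2\rfloor$.
\end{thm}

This implies Theorem \ref{main intro}, because $2\lfloor d/2\rfloor\geq d-1$, and because the transfer shows that pullback to a smaller tame level is injective after inverting $p$.

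We will detect classes on the components of the supersingular locus. Set
\[
\tH^i(M)_C=\Bigl(\varprojlim_r\varinjlim_mH^i(X(Mp^m),\cO_C/p^r)\Bigr)[1/p].
\]
Fix a vertex lattice $\Lambda\subseteq\VV$ of maximal type and let $S=\cN_\Lambda$, which has dimension $\lfloor d/2\rfloor\geq1$. By \eqref{unif}, each $g\in I(\A_f^\ell)$ gives compatible maps $S\to\ol X(Mp^m)$, $z\mapsto[z,g]$. Pulling back along them defines a homomorphism of graded rings
\[
\res_g\colon\tH^*(M)_C\to H^*(S,C),
\]
compatible with changing $M$. We write $\res(c)$ for the function $g\mapsto\res_g(c)$.

\begin{thm}\label{key}
The following hold for all sufficiently divisible $M$ prime to $p\ell$.
\begin{enumerate}
\item The space $\res(\tH^1(M)_C)$ is infinite dimensional over $C$.
\item There are $c_1,\dots,c_b\in\tH^1(M)_C$ such that $\res_g(c_1),\dots,\res_g(c_b)$ span $H^1(S,C)$ for every $g\in I(\A_f^\ell)$.
\end{enumerate}
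\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $1\leq i\leq2\dim S$, and let $c\in\tH^1(M)_C$ satisfy $\res_g(c)\neq0$ for some $g$. By Lemma \ref{cup}(1) and Theorem \ref{key}(2), there are indices $a_2,\dots,a_i$ with $\res_g(c\cup c_{a_2}\cup\dots\cup c_{a_i})\neq0$. So these cup products embed $\res(\tH^1(M)_C)$ into a sum of $b^{i-1}$ copies of $\res(\tH^i(M)_C)$. By Theorem \ref{key}(1), the latter space is infinite dimensional.

Suppose that $\tH^i(M)[1/p]$ were finite dimensional, and let $\mathscr{F}$ be its image under $\res$. This is a finite dimensional space of $H^i(S,\Q_p)$-valued functions. Every continuous $\Q_p$-linear map $C\to\Q_p$ induces a map $\tH^i(M)_C\to\tH^i(M)[1/p]$, and so carries $\res(\tH^i(M)_C)$ into $\mathscr{F}$. Such maps separate the points of $C$. Hence $\res(\tH^i(M)_C)\subseteq\mathscr{F}\otimes_{\Q_p}C$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

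We first normalize the polarization of $\cA$. For $v\mid\ell$, the isomorphism $\End(V^+_v)\cong\fB\otimes_FF_v\cong\End(\VV_v^+)$ respects involutions, so it comes from a similitude between $V_v^+$ and $\VV^+_v$. Under it, the Riemann form becomes $\tr(\delta_v(\cdot,\cdot))$ for some $\delta_v$ of trace zero. Multiplying the polarization by a totally positive element of $F$ does not affect Lemma \ref{CM}, so we may assume that every $\delta_v$ is a unit.

Let $\bigotimes_v\omega_v$ be the adelic Weil representation of the symplectic space $V^+$, and let $\Theta$ be the theta functional on it. We use the standard additive character of $\A_\Q/\Q$, with the sign for which theta series are holomorphic. By \cite[Proposition 3.1.1]{GR}, we can let $H(\A)$ act on this representation in such a way that $\Theta$ is $H(F)$-invariant. The restriction of $\omega_{v_0}$ to $J^+$ is the representation of \S\ref{subsec: weil}.

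Let $\varphi_\infty$ be the Gaussian attached to the complex structure of $\cA(\CC)$. For each $v\mid\ell$ with $v\neq v_0$, Lemma \ref{lattice model} provides a nonzero vector $\varphi_v\in\omega_v$ fixed by the $v$-component of $K_I^+(M)$. Let $\varphi^0$ be the tensor product of $\varphi_\infty$ and these vectors. Let $\omega^\ell$ be the restricted tensor product of the $\omega_v$ over the finite places not dividing $\ell$. For $x\in\omega_{v_0}$ and $\varphi\in\omega^\ell$, set
\[
\vartheta_{x,\varphi}(h)=\Theta\bigl(h\cdot(\varphi^0\otimes x\otimes\varphi)\bigr),\qquad h\in H(\A).
\]
These are holomorphic automorphic forms of one fixed scalar weight. So Proposition \ref{ev} gives continuous functions
\[
f_{x,\varphi}=\ev(\vartheta_{x,\varphi})\colon I^+(F)\backslash I^+(\A_f)\to C.
\]

\begin{lem}\label{nonzero}
For every nonzero $x\in\omega_{v_0}$ there is a pure tensor $\varphi\in\omega^\ell$ with $\vartheta_{x,\varphi}(1)\neq0$.
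\end{lem}

\begin{proof}
Start with any nonzero pure tensor $\varphi$. Let $w\in V^+\otimes_F\A$ act through the Heisenberg group. The function $w\mapsto|\Theta(w\cdot(\varphi^0\otimes x\otimes\varphi))|$ is continuous and invariant under $V^+$. It is not identically zero, by Fourier inversion. By weak approximation, $V^++V^+\otimes_F\A_f^\ell$ is dense in $V^+\otimes_F\A$. So the function is nonzero at some $w\in V^+\otimes_F\A_f^\ell$. Replace $\varphi$ by $w\cdot\varphi$.
\end{proof}

Since $2n\geq5$, Proposition \ref{j} gives maps $j_{\Lambda'}$ for the vertex lattices $\Lambda'\subseteq\VV^+$. We abbreviate
\[
j=j_{\Lambda\oplus\Lambda_0}\colon H_1(S,C)\hookrightarrow\omega_{v_0}.
\]

\begin{prop}\label{classes}
Suppose that $\Delta^+(M)$ is small, and that $\varphi\in\omega^\ell$ is fixed by the part of $K_I^+(M)$ away from $p\ell$. Then there is a class $c_\varphi\in\tH^1(M)_C$ such that
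\[
\langle\res_g(c_\varphi),x\rangle=f_{j(x),\varphi}(g)\qquad\text{for all }g\in I(\A_f^\ell),\ x\in H_1(S,C).
\]
\end{prop}

\begin{proof}
For a vertex lattice $\Lambda'\subseteq\VV^+$ and $g\in I^+(\A_f^{v_0})$, define
\[
\beta_{\Lambda',g}\colon H_1(\cN^+_{\Lambda'})\to C,\qquad x\mapsto f_{j_{\Lambda'}(x),\varphi}(g).
\]
These maps are compatible with inclusions of lattices. By the equivariance in Propositions \ref{j} and \ref{ev},
\begin{equation}\label{translate}
\beta_{h\Lambda',g}(hx)=f_{j_{\Lambda'}(x),\varphi}(gh)\qquad(h\in J^+).
\end{equation}
The functions on the right are left invariant under $I^+(F)$, so
\begin{equation}\label{invariance}
\beta_{\gamma\Lambda',\gamma g}(\gamma x)=\beta_{\Lambda',g}(x)\qquad(\gamma\in I^+(F)).
\end{equation}

There are finitely many $J^+$-orbits of vertex lattices, and each $H_1(\cN^+_{\Lambda'})$ is finitely generated. So \eqref{translate} expresses all the $\beta_{\Lambda',g}$ through finitely many continuous functions on the compact space $I^+(F)\backslash I^+(\A_f)$. These functions are bounded and uniformly continuous. After scaling $\varphi$, we may thus assume that every $\beta_{\Lambda',g}$ takes values in $\cO_C$. Moreover, for each $r$ there is an $m$ such that $\beta_{\Lambda',g}\bmod p^r$ depends only on $\Lambda'$ and the coset $gK_I^+(Mp^m)$.

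By \eqref{invariance}, the family $(\beta_{\Lambda',1}\bmod p^r)_{\Lambda'}$ is then invariant under $\Delta^+(Mp^m)$. Propositions \ref{glue} and \ref{lefschetz} attach to it a class in
\[
H^1(Y^+(Mp^m),\cO_C/p^r)=H^1(X^+(Mp^m),\cO_C/p^r).
\]
These classes are compatible as $m$ and $r$ vary. Pull them back to the $X(Mp^m)$, pass to the limit, and divide by $(\ell+1)^2$ to define $c_\varphi$.

To compute $\res_g$ at level $Mp^m$, write $g=\gamma k$ with $\gamma\in I(F)$ and $k\in K_I(Mp^m)$. Then $[z,g]=[\gamma^{-1}z,1]$. Writing $\Lambda^+=\Lambda\oplus\Lambda_0$, our class modulo $p^r$ pulls back on $S$ to $(\ell+1)^2$ times
\[
\beta_{\gamma^{-1}\Lambda^+,1}\circ\gamma^{-1}=\beta_{\Lambda^+,\gamma}\equiv\beta_{\Lambda^+,g}\pmod{p^r}.\qedhere
\]
\end{proof}

The hypothesis of Proposition \ref{classes} puts no condition on the component of $\varphi$ at $p$. We now vary that component. Write $\omega^\ell=\omega_p\otimes\omega^{p\ell}$.

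\begin{prop}\label{infinite}
There is a vector $\varphi'\in\omega^{p\ell}$ such that, as $\varphi_p$ runs through $\omega_p$, the functions
\[
H_1(S,C)\times I(\A_f^\ell)\to C,\qquad(x,g)\mapsto f_{j(x),\varphi_p\otimes\varphi'}(g)
\]
span an infinite dimensional space.
\end{prop}

\begin{proof}
Let $T(\varphi_p)$ be the function $(x,h)\mapsto\vartheta_{j(x),\varphi_p\otimes\varphi'}(h)$ on $H_1(S,C)\times\SU(V)(\A)$. By Lemma \ref{nonzero}, we can choose $\varphi'$ so that the linear map $T$ is nonzero.

We claim that $T$ has infinite dimensional image. The image is a smooth representation of $\SU(V)(F_p)$ under right translation. As $V$ is a hermitian space of dimension at least $3$ over a field, $\SU(V)$ is isotropic at every place above $p$. So $\SU(V)(F_p)$ has no proper open normal subgroup, and it would act trivially on the image if that were finite dimensional. By strong approximation, each function $T(\varphi_p)(x,\cdot)$ would then be constant. Its value would be a $J_\Lambda$-invariant linear form in $x\in H_1(S,C)$, hence zero by Theorem \ref{VW}(3). This contradicts $T\neq0$ and proves the claim.

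It remains to show that $T(\varphi_p)=0$ whenever the function in the statement vanishes. Fix $x$, and suppose that $f=f_{j(x),\varphi_p\otimes\varphi'}$ vanishes on $I(\A_f^\ell)$. By weak approximation, $I(F)I(\A_f^\ell)$ is dense in $I(\A_f)$, so $f$ vanishes on $I(\A_f)$. In particular it vanishes on $I(\A_f^p)=\SU(V)(\A_f^p)$, where it agrees with $\vartheta_{j(x),\varphi_p\otimes\varphi'}$ by Proposition \ref{ev}. By weak approximation again, $\SU(V)(F)\SU(V)(\A_f^p)$ is dense in $\SU(V)(\A)$. So this theta series vanishes on $\SU(V)(\A)$.
\end{proof}

Part (1) of Theorem \ref{key} follows from Propositions \ref{classes} and \ref{infinite}, for any $M$ such that $\Delta^+(M)$ is small and $\varphi'$ has level $M$.

For part (2), define $y_\varphi(g)\in H^1(S,C)$ by $\langle y_\varphi(g),x\rangle=f_{j(x),\varphi}(g)$, for $\varphi\in\omega^\ell$ and $g\in I(\A_f^\ell)$. Let $\Omega$ be the set of $g$ at which the $y_\varphi(g)$ span $H^1(S,C)$. It is open, and it is stable under right translation by $I(\A_f^{p\ell})$. It contains $1$, by Lemma \ref{nonzero} and the injectivity of $j$.

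Let $\Sigma\subseteq I(F)$ be the subgroup of elements which stabilize $\Lambda$, and which lie in $K_I(M)$ at the other places above $\ell$. It is dense in $I(F_p)$ by weak approximation, and it is cocompact in $I(\A_f^\ell)$. By \eqref{invariance} we have $y_\varphi(\gamma g)=\gamma\cdot y_\varphi(g)$ for $\gamma\in\Sigma$. So $\Omega$ is stable under left translation by $\Sigma$, and therefore $\Omega=I(\A_f^\ell)$.

The set where a given finite family of the $y_\varphi$ spans is also open and $\Sigma$-stable. By compactness of $\Sigma\backslash I(\A_f^\ell)$, one finite family $y_{\varphi_1},\dots,y_{\varphi_b}$ spans everywhere. For sufficiently divisible $M$, Proposition \ref{classes} applies to every $\varphi_a$, and we take $c_a=c_{\varphi_a}$. This finishes the proof of Theorem \ref{key}. \qed

\section{The congruence kernel}\label{sec: csp}

\subsection{An application of Theorem \ref{main}}

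Fix $M$ as in Theorem \ref{main} and let $\Gamma_m=G(F)\cap K(Mp^m)$, the fundamental group of $X(Mp^m)$.

\begin{thm}\label{csp}
The congruence kernel $\mathscr{C}(G)$ surjects continuously onto $\Z_p^r$ for every $r$.
\end{thm}

\begin{proof}
Let $\Pi=\bigcap_m\widehat\Gamma_m$, the intersection being taken in the profinite completion $\widehat\Gamma_0$. Then $\Hom_{\mathrm{cts}}(\Pi,\Z/p^r)=\varinjlim_mH^1(\Gamma_m,\Z/p^r)$, so
\[
\tH^1(M)=\Hom_{\mathrm{cts}}(\Pi,\Z_p).
\]
Let $K^p$ be the part of $K(M)$ away from $p$. Strong approximation gives an exact sequence
\[
1\to\mathscr{C}(G)\to\Pi\to K^p\to1.
\]
The group $K^p$ is a product, over the primes $q\neq p$, of virtually pro-$q$ groups, so $\Hom_{\mathrm{cts}}(K^p,\Z_p)=0$. Hence $\tH^1(M)$ injects into $\Hom_{\mathrm{cts}}(\mathscr{C}(G),\Z_p)$, which has infinite rank by Theorem \ref{main}. Any $r$ linearly independent homomorphisms map $\mathscr{C}(G)$ onto an open subgroup of $\Z_p^r$.
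\end{proof}

We end by recording what Theorem \ref{main} says at finite level.

\begin{cor}
For $0<i<d$, the dimension of $H^i(X(Mp^m),\F_p)$ tends to infinity with $m$. For every $r$, the group $H_1(X(Mp^m),\Z)$ surjects onto $(\Z/p^r)^r$ once $m$ is large.
\end{cor}

\begin{proof}
Suppose that $\varinjlim_mH^i(X(Mp^m),\F_p)$ were finite. By d\'evissage the same would hold with coefficients $\Z/p^r$. Passing to the limit over $r$ in the Bockstein sequences, the pro-$p$ group $\tH^i(M)$ would have finite reduction modulo $p$, and so would be finitely generated. This contradicts Theorem \ref{main}. So the direct limit is infinite dimensional, which gives the first claim.

For the second, the proof of Theorem \ref{csp} shows that $\Pi$ surjects continuously onto $(\Z/p^r)^r$. Such a surjection extends to $\widehat\Gamma_m$ for all large $m$.
\end{proof}

When $n$ is prime, the rational Betti numbers of $X(Mp^m)$ in these degrees are at most $1$, and the groups $H_1(X(Mp^m),\Z)$ are finite \cite{clozel}.

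\end{document}
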